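\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath, amsfonts}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{thm}[lemma]{THEOREM}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{cor}[lemma]{COROLLARY}
\newtheorem{defn}[lemma]{DEFINITION}
\numberwithin{equation}{section}

\newcommand{\pf}[1]{\noindent\textbf{Proof#1:}}
\newcommand{\BOX}{\rule{2mm}{2mm}\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Critical points and cellularity for H\'enon maps]{Critical points and cellularity for H\'enon maps with connected Julia set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A dissipative polynomial diffeomorphism of $\C^2$ has connected Julia set if and only if the product $G^+G^-$ of its Green functions has no critical point off its zero set. This happens if and only if the filled Julia set is a nested intersection of smooth $4$-balls, with complement diffeomorphic to $S^3\times\R$. Neither hyperbolicity nor a small Jacobian is assumed. For all such maps with connected Julia set, the fibers of the Bedford-Smillie solenoid map are connected, and almost every fiber is a point.
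\end{abstract}
\maketitle

\section{Introduction}

In this paper we find critical points that decide whether the Julia set of a H\'enon map is connected, and we describe how the filled Julia set sits in $\C^2$ when it is. Both results come from a holomorphic motion which lives in the phase space of a single map.

Our model is the classical picture in one variable \cite{M}. For a polynomial of degree $d\ge2$, the Julia set is connected exactly when the Green function has no critical point outside the filled Julia set $K$. In that case the B\"ottcher coordinate identifies $\C\setminus K$ with the exterior of the unit disk. So $K$ is a nested intersection of closed disks, and the dynamics on the escaping set depends only on $d$.

Now let $H$ be a H\'enon map, by which we mean a finite composition of maps
\[(x,y)\mapsto(y,P_j(y)-b_jx),\qquad \deg P_j\ge2,\quad b_j\neq0.\]
Write $d$ for its degree and $b$ for its Jacobian. The map is dissipative if $|b|<1$, and the case $|b|>1$ reduces to this one by passing to $H^{-1}$. Let $K^\pm$ be the set of points with bounded orbit under $H^{\pm1}$, and put $U^\pm=\C^2\setminus K^\pm$ and $J^\pm=\partial K^\pm$. The filled Julia set is $K=K^+\cap K^-$ and the Julia set is $J=J^+\cap J^-$. The Green functions $G^\pm$ measure the rates of escape in forward and backward time.

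Neither $H$ nor $G^\pm|_{U^\pm}$ has a critical point, and two substitutes have been studied. Bedford and Smillie \cite{BS6} proved that a dissipative map has connected Julia set exactly when $G^+$ has no critical points along unstable manifolds, a measurable family of entire curves (see also \cite{D1}). The second substitute, due to Hubbard, is the ``critical locus''
\[\cC=\{p\in U^+\cap U^-:\ \partial G^+\wedge\partial G^-=0\}.\]
This is an analytic curve, but it is never empty \cite{BS5}. It has been described for small perturbations of polynomials \cite{LR,F} and in a horseshoe region \cite{FRT}. We are not aware of an earlier criterion for connectivity in terms of $\cC$. Descriptions of the topology of connected Julia sets have relied on a small Jacobian \cite{HO2} or on hyperbolicity \cite{BS7}.

We look instead at the product $G^+G^-$, which is invariant under $H$ and smooth on $U^+\cap U^-$. Define an invariant function $\rho:\cC\to\C^*$ by
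\[\frac{\partial G^-}{G^-}=\rho\,\frac{\partial G^+}{G^+}.\]
The critical points of $G^+G^-$ in $U^+\cap U^-$ are the points of $\cC$ at which $\rho=-1$.

\begin{thm}\label{main}
For a dissipative H\'enon map the following are equivalent.
\begin{enumerate}
\item $J$ is connected.
\item $G^+G^-$ has no critical point in $U^+\cap U^-$.
\item $|\rho|<1$ at every point of the critical locus.
\item $K$ is cellular: it is the intersection of a sequence of smoothly embedded closed $4$-balls, each in the interior of the one before.
\item $\C^2\setminus K$ is diffeomorphic to $S^3\times\R$.
\end{enumerate}
\end{thm}

In the plane every polynomially convex continuum is cellular. In $\C^2$ this is false, as the annulus $\{xy=1,\ |x|\le2,\ |y|\le2\}$ shows. So (4) and (5) express a dynamical restriction: as soon as $K$ is connected, it has the \v Cech cohomology of a point. Condition (2) also gives a counterpart of the B\"ottcher conjugacy, valid across the whole dissipative connectedness locus.

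\begin{cor}\label{model}
Two dissipative H\'enon maps with connected Julia sets and the same multidegree $(\deg P_j)_j$ are conjugate on $U^+\cap U^-$ by a $C^\infty$ diffeomorphism that preserves $G^+G^-$.
\end{cor}

\begin{cor}\label{real}
If a dissipative H\'enon map has real coefficients and $J$ is connected, then $K\cap\R^2$ is nonempty and connected and does not separate $\R^2$.
\end{cor}

When $H$ is dissipative and $J$ is connected, Bedford and Smillie \cite{BS6} extend the B\"ottcher function $\varphi^+$ to $J^-_+=J^-\cap U^+$. The formula $\Phi(p)=(\varphi^+(H^tp))_{t\in\mathbb Z}$ then semiconjugates $H$ to the shift on the exterior solenoid
\[\Sigma_+=\{(z_t)_{t\in\mathbb Z}:\ |z_t|>1,\ z_{t+1}=z_t^d\}.\]
For hyperbolic maps $\Phi$ is a finite covering \cite{BS7}. Using the holomorphic motion of Buzzard and Verma \cite{BV}, Mummert \cite{Mu} showed that its degree is constant in hyperbolic families, and that it equals one for maps obtained by deforming a hyperbolic polynomial. He left the other cases open. Theorem \ref{main} gives control of the fibers with no hyperbolicity at all.

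\begin{thm}\label{fibers}
Let $H$ be dissipative with connected Julia set. Every fiber of $\Phi:J^-_+\to\Sigma_+$ is a non-separating continuum in a holomorphic disk, and almost every fiber is a single point.
\end{thm}

Here ``almost every'' holds on each transversal $\{z_0=\zeta\}$, for the measure that gives mass $d^{-n}$ to each choice of $z_{-n}$. Thus $\Phi$ is always a measurable conjugacy. It is a topological conjugacy whenever its fibers are totally disconnected, and in particular whenever $H$ is hyperbolic. We do not prove that every fiber is a point in general.

The starting point of the proofs is the observation in \cite{BS6} that the leaves of $J^-_+$ form a holomorphic motion with $\log\varphi^+$ as the parameter. As in \cite{BV} and \cite{Mu}, where the motion is over parameter space, we gain information by extending the motion. The extension provides a holomorphic half-plane through every point of $U^+\cap U^-$ (section 3), and the Schwarz lemma on these half-planes gives $|\rho|\le1$. In section 4 we show that equality contradicts dissipation. Theorem \ref{main} and Corollary \ref{real} are proved in section 5, Corollary \ref{model} in section 6, and Theorem \ref{fibers} in section 7.

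\section{Preliminaries}

By \cite{FM}, a polynomial diffeomorphism of $\C^2$ with nontrivial dynamics is conjugate to
\[H=F_m\circ\dots\circ F_1,\qquad F_j(x,y)=(y,P_j(y)-b_jx),\]
with $P_j$ monic of degree $d_j\ge2$. We work with this form, so $d=\prod d_j$ and $b=\prod b_j$. The inverse of $H$ is linearly conjugate to a map of the same form. Hence each statement about $H$ has a counterpart with the signs $+$ and $-$ exchanged.

The following facts can be found in \cite{FM,HO1,BS1,BS2}.
\begin{itemize}
\item $G^\pm$ is continuous, nonnegative and plurisubharmonic, with zero set $K^\pm$, and $G^\pm\circ H^{\pm1}=dG^\pm$. The function $\max(G^+,G^-)$ is proper.
\item On $U^\pm$ the form $\eta^\pm:=2\partial G^\pm$ is holomorphic, closed and nowhere zero. Its real part is the differential of $G^\pm$, and its kernel defines a foliation $\mathcal G^\pm$.
\item $J^\pm$ is connected, and therefore so is $K^\pm$.
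\item If $|b|<1$, then $K^-$ has zero volume and $K^-=J^-$.
\end{itemize}
Put
\[\Omega=U^+\cap U^-,\qquad\Gamma=G^+G^-.\]
Since $H$ translates $\log G^+$ by $\log d$, the quotient $\Omega/H$ is a manifold. The set $\{1\le G^+\le d\}$ meets every orbit in $\Omega$, so
\begin{equation}\label{proper}
\Gamma:\Omega/H\to(0,\infty)\ \text{ is proper.}
\end{equation}

Let $V^+=\{|y|\ge|x|,\ |y|\ge R_0\}$, with $R_0$ large. The B\"ottcher function $\varphi^+=y+O(1)$ is holomorphic on $V^+$, with $\log|\varphi^+|=G^+$ and $\varphi^+\circ H=(\varphi^+)^d$. The pair $(x,\zeta)=(x,\varphi^+)$ is a coordinate system there \cite[\S1]{BS6}. The set $\{G^-\le1\}=H\{G^-\le d\}$ lies in the image under $H$ of the union of $V^+$ and a bidisk, so $|x|=O(1+|y|^{1/2})$ on it. We can therefore fix $R$ so that the coordinates identify an open set $\cV\subset V^+$ with $\{|\zeta|>R,\ |x|<|\zeta|/2\}$, and
\begin{equation}\label{trap}
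\{G^+>\log R,\ G^-\le1\}\subset\cV\cap\{|x|<|\zeta|/4\}.
\end{equation}
Every compact subset of $U^+$ is mapped into the left side of \eqref{trap} by all high iterates of $H$. For $|\zeta|>R$ let
\[D_\zeta=\cV\cap\{\varphi^+=\zeta\},\qquad X_\zeta=K^-\cap D_\zeta.\]
Then $D_\zeta$ is a disk with coordinate $x$, and $X_\zeta$ is a compact subset of it. The B\"ottcher function of $H^{-1}$ is written $\varphi^-$, and its domain $V^-$.

Following \cite{BS6}, $H$ is unstably connected if some component of $W^u(p)\cap U^+$ is simply connected, where $p$ is a saddle periodic point. This does not depend on $p$. The map $H$ is stably connected if $H^{-1}$ is unstably connected. Let $\HH=\{\re w>0\}$.

\begin{thm}[Bedford-Smillie \cite{BS6}]\label{bs}\
\begin{enumerate}
\item[(a)] $J$ is connected if and only if $K$ is. If $|b|<1$, then $J$ is connected if and only if $H$ is unstably connected, and $H$ is never stably connected.
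\item[(b)] If $H$ is unstably connected, then $J^-_+$ has a lamination by Riemann surfaces in which every leaf is dense. The function $\varphi^+$ extends continuously to $J^-_+$, with $\varphi^+\circ H=(\varphi^+)^d$. On each leaf, $\varphi^+$ is a holomorphic covering of $\{|\zeta|>1\}$ and $\Phi$ is injective.
\item[(c)] Let $\psi:\HH\to J^-_+$ be holomorphic and injective, with $G^+\psi(w)=\re w$. Suppose that for each $k\in\mathbb Z$ the set $H^k\psi(\HH)$ is equal to or disjoint from $\psi(\HH)$. Then $\varphi^+$ extends continuously to $J^-_+$, with $\varphi^+\circ H=(\varphi^+)^d$.
\end{enumerate}
\end{thm}

For (a) see section 5, Theorem 0.2 and Corollary 7.4 of \cite{BS6}, and for (b) see Theorems 2.1, 3.2 and 4.1. The hypothesis of (c) is condition $(\dagger)$ of that paper, and its conclusion is Theorem 2.1(1). In case (b), the external rays are the curves in the leaves along which $\arg\varphi^+$ is constant.

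\section{Holomorphic motions}

A holomorphic motion of $E\subset\C$ over a domain $D$ is a map $\alpha:D\times E\to\C$ which is holomorphic in the first variable, injective in the second, and the identity at some base point of $D$.

\begin{thm}[S{\l}odkowski \cite{Sl}, Bers-Royden \cite{BR}]\label{slod}
A holomorphic motion over a half-plane extends to a holomorphic motion of $\C$. The resulting homeomorphism of $\C$ from time $w_1$ to time $w_2$ is quasiconformal, with dilatation at most $\exp{\rm dist}(w_1,w_2)$. The distance is taken in the hyperbolic metric of curvature $-1$.
\end{thm}

For the rest of this section and all of the next, $H$ is dissipative and $J$ is connected. Let $\HH_R=\{\re w>\log R\}$.

\begin{lemma}\label{motion}
There is a holomorphic motion $\alpha$ of $\C$ over $\HH_R$ with the following property. A graph $x=\alpha(w,a)$ that meets the region $|x|<|e^w|/3$ stays in it, and the corresponding curve $w\mapsto(\alpha(w,a),e^w)$ in $\cV$ either lies in a leaf of $J^-_+$ or misses $K^-$.
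\end{lemma}

\pf{} Recall that $K^-=J^-$. Lift $w\mapsto e^w$ to the leaves of $J^-_+$ in all possible ways, using Theorem \ref{bs}(b). This writes $\{(x,w):x\in X_{e^w}\}$ as a disjoint union of holomorphic graphs over $\HH_R$. By \eqref{trap} they lie in $|x|<|e^w|/4$. Together with the graphs $x=ce^w$, $|c|\ge1/3$, they form a holomorphic motion. Extend it by Theorem \ref{slod}. The stated property holds because distinct graphs are disjoint. \BOX

\begin{defn}
A {\bf B\"ottcher disk} is a holomorphic map $\tau:\HH\to\Omega$ such that $G^+\tau(w)=\re w$.
\end{defn}

\begin{lemma}\label{disks}
Let $p_1,p_2\in\Omega$ lie on one plaque of $\mathcal G^+$, and let $\re w_0=G^+(p_1)$. There are B\"ottcher disks $\tau_1,\tau_2$ with $\tau_j(w_0)=p_j$. They are locally uniform limits of holomorphic maps $\tau_{j,n}$ such that $G^+\tau_{j,n}(w)=\re w$ and $\tau_{j,n}(w_0)=p_j$. If $p_1\ne p_2$, then $\tau_{1,n}(w)\neq\tau_{2,n}(w)$ for all $w$.
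\end{lemma}

\pf{} Join $p_1$ to $p_2$ by an arc in the plaque. For large $n$ the image of this arc under $H^n$ lies in the left side of \eqref{trap}, and hence in a single disk $D_\zeta$. Write $\zeta=\exp(d^nw_0+is_n)$ with $s_n$ real. Let $\gamma_{j,n}:\HH_R\to\cV$ be the curve of Lemma \ref{motion} that passes through $H^np_j$ at time $d^nw_0+is_n$, and put
\[\tau_{j,n}(w)=H^{-n}\gamma_{j,n}(d^nw+is_n),\qquad\re w>d^{-n}\log R.\]
These maps have the three listed properties, and they miss $K^-$. So $G^-\tau_{j,n}$ is a positive harmonic function, whose value at $w_0$ does not depend on $n$. By Harnack's inequality it is bounded away from $0$ and $\infty$ on compact subsets of $\HH$, uniformly for large $n$. Since $\max(G^+,G^-)$ is proper, Montel's theorem gives a subsequence along which both maps converge. The limits are B\"ottcher disks. \BOX

\section{A Schwarz lemma on the critical locus}

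Let $\tau$ be a B\"ottcher disk. Then $\tau^*\eta^+=dw$ and $\tau^*\eta^-=A_\tau'(w)\,dw$, where $A_\tau:\HH\to\HH$ is holomorphic and $\re A_\tau=G^-\tau$. The map $A_\tau$ is determined up to an imaginary constant.

\begin{prop}\label{weak}
We have $|\rho|\le1$ on $\cC$. If $|\rho(p)|=1$, then $A_\tau$ is an automorphism of $\HH$ for every B\"ottcher disk $\tau$ through $p$.
\end{prop}

\pf{} Let $p\in\cC$. By Lemma \ref{disks} there is a B\"ottcher disk with $\tau(w_0)=p$. For any such disk, evaluating the equation that defines $\rho$ on $\tau'(w_0)$ gives
\begin{equation}\label{deriv}
A_\tau'(w_0)=\rho(p)\,\frac{\re A_\tau(w_0)}{\re w_0}.
\end{equation}
Both claims now follow from the Schwarz-Pick lemma. \BOX

To study the case of equality, take local coordinates $(z,w)$ on $\Omega$ with $\re w=G^+$, and a holomorphic function $g$ with $\re g=G^-$. Then $\cC=\{g_z=0\}$, and on this set $g_w\neq0$ and $\rho=g_w\re w/\re g$.

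The function $g_z$ does not vanish identically on any plaque. Otherwise, after applying an iterate of $H$, the function $G^-$ would be constant on an open subset of some $D_\zeta\setminus X_\zeta$, and hence on a component of that set. This is impossible, since $G^-$ is continuous and vanishes exactly on $X_\zeta\ne\emptyset$. So $\cC$ is a curve, and $w$ is nonconstant on each of its branches.

\begin{lemma}\label{unique}
Suppose $|\rho|\equiv1$ along a graph $z=c(w)$ contained in $\cC$. For all $w_1$ outside a discrete set, every B\"ottcher disk with $\tau(w_1)=(c(w_1),w_1)$ satisfies $\tau(w)=(c(w),w)$ near $w_1$.
\end{lemma}

\pf{} Put $A(w)=g(c(w),w)$. Since $g_z=0$ on the graph, $A'=g_w$, and so $|A'|/\re A=1/\re w$. A holomorphic local isometry of $\HH$ is the restriction of an automorphism, which we also call $A$. The function $g-A(w)$ vanishes on the graph but not identically. Hence
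\[g(z,w)-A(w)=(z-c(w))^kE(z,w),\qquad E(c(w),w)\not\equiv0.\]
Take $w_1$ with $E(c(w_1),w_1)\neq0$. Near $(c(w_1),w_1)$ the set $\{g=A(w)\}$ is then exactly the graph.

Let $\tau$ be as in the statement. Its second coordinate near $w_1$ is $w$, and we may take $A_\tau=g\circ\tau$. By Proposition \ref{weak}, $A_\tau$ is an automorphism of $\HH$. By \eqref{deriv} it has the same value and derivative as $A$ at $w_1$, so $A_\tau=A$. Thus $\tau$ lies in $\{g=A(w)\}$ near $w_1$. \BOX

Call a B\"ottcher disk $\tau$ {\bf extremal} if $\tau(\HH)\subset\cC$ and $A_\tau$ is an automorphism. By \eqref{deriv}, $|\rho|\equiv1$ along such a disk.

\begin{lemma}\label{extremal}
If $|\rho|=1$ at some point of $\cC$, then there is an extremal disk. If two extremal disks satisfy $\tau_1(w_0)=\tau_2(w_0)$ for some $w_0$, then $\tau_1=\tau_2$.
\end{lemma}

\pf{} The first step is the case of equality in Ahlfors' form of the Schwarz lemma \cite{A}. Parametrize a branch of $\cC$ through the given point by a variable $s$ in a disk. On this branch $dg=g_w\,dw$, and the function
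\[v=\log|\rho|=\log|g_w|+\log\re w-\log\re g\]
is smooth. With $a=|dw/ds|^2/(\re w)^2$ we compute
\[\Delta v=-a+|\rho|^2a=(e^{2v}-1)\,a\ \ge\ 2av.\]
We have $v\le0$ by Proposition \ref{weak}, with equality at an interior point. The strong maximum principle for $\Delta-2a$ gives $v\equiv0$.

Near a point where $dw/ds\neq0$ the branch is a graph. By Lemmas \ref{disks} and \ref{unique}, some B\"ottcher disk agrees with this graph on an open set. It lies in $\cC$ by analytic continuation, and it is extremal by Proposition \ref{weak}.

For the second claim, choose coordinates in which $\tau_j(w)=(c_j(w),w)$ near $w_0$, and suppose $c_1\not\equiv c_2$. Pick $w_1$ close to $w_0$ with $c_1(w_1)\neq c_2(w_1)$, outside the two discrete sets given by Lemma \ref{unique}. Apply Lemma \ref{disks} to the points $\tau_1(w_1)$ and $\tau_2(w_1)$ at time $w_1$. By Lemma \ref{unique} the disks it produces are $\tau_1$ and $\tau_2$. Over a small disk containing $w_0$ and $w_1$, the approximating maps are graphs $(c_{j,n}(w),w)$, and $c_{1,n}-c_{2,n}$ has no zero. By Hurwitz's theorem $c_1-c_2$ has no zero there. This contradicts $c_1(w_0)=c_2(w_0)$. \BOX

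\begin{thm}\label{strict}
If $H$ is dissipative and $J$ is connected, then $|\rho|<1$ on $\cC$.
\end{thm}

\pf{} Suppose not. We reparametrize the extremal disks so that time runs backward. Let $\cE$ be the set of all maps $\psi=\tau\circ A_\tau^{-1}$, with $\tau$ extremal and with any choice of the constant in $A_\tau$. Each $\psi\in\cE$ satisfies
\[G^-\psi(w)=\re w,\qquad G^+\psi(w)=\re B(w),\]
where $B$ is an automorphism of $\HH$. The set $\cE$ is nonempty, and it is invariant under the operations
\[\psi(w)\mapsto\psi(w+is),\quad s\in\R,\qquad\qquad\psi(w)\mapsto H^k\psi(d^kw),\quad k\in\mathbb Z.\]
By Lemma \ref{extremal}, two members of $\cE$ through one point trace the same germ of curve there, and both parametrize it by a primitive of $\eta^-$. So
\begin{equation}\label{star}
\psi_1(w_1)=\psi_2(w_2)\quad\Longrightarrow\quad\psi_1(w+w_1-w_2)\equiv\psi_2(w),
\end{equation}
where $w_1-w_2$ is necessarily imaginary.

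Let $\overline\cE$ be the closure of $\cE$ under locally uniform convergence of maps $\HH\to\C^2$. It is invariant under the same operations, and its members satisfy $G^-\psi(w)=\re w$. Property \eqref{star} passes to $\overline\cE$. Indeed, near a common point of two limit maps, use a primitive of $\eta^-$ as one coordinate. The approximating maps are graphs over this coordinate, and any two of them are disjoint or equal by \eqref{star}. By Hurwitz's theorem the two limit graphs are equal.

After a translation we can take $\psi\in\cE$ whose automorphism $B$ is finite at the boundary point $0$. The maps $\psi_n(w)=H^{-n}\psi(w/d^n)$ belong to $\cE$, and
\[G^+\psi_n(w)=d^{-n}\re B(w/d^n)\longrightarrow0\]
locally uniformly. So a subsequence converges to some $\psi_\infty\in\overline\cE$. Its values lie in $K^+\cap\overline{U^+}=J^+$ and in $U^-$.

We claim that $\psi_\infty$ is injective. Otherwise it has a period $is\neq0$, by \eqref{star}. The map $H^k\psi_\infty(d^kw)$ then has period $is/d^k$. For $\re w$ large this map takes values in $V^-$, and its composition with $\varphi^-$ is a nonzero constant times $e^w$. Hence $s/d^k\in2\pi\mathbb Z$ for every $k$, which is absurd.

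By \eqref{star}, each set $H^k\psi_\infty(\HH)$ is equal to or disjoint from $\psi_\infty(\HH)$. So Theorem \ref{bs}(c) applies to $H^{-1}$: the function $\varphi^-$ extends continuously to $J^+\cap U^-$, with $\varphi^-\circ H^{-1}=(\varphi^-)^d$. Iterating a curve backward into $V^-$, we see that $\frac1{2\pi}\int_\gamma\im\eta^-$ is the winding number of $\varphi^-$ along $\gamma$, for each smooth closed curve $\gamma$ in $J^+\cap U^-$. In particular it is an integer.

Let $p$ be a saddle periodic point, so that $W^s(p)\cong\C$ lies in $J^+$. By Theorem \ref{bs}(a), $H$ is not stably connected. Hence some smooth Jordan curve $\gamma\subset W^s(p)\cap U^-$ surrounds a point of $K^-$ in $W^s(p)$. Inside $\gamma$ the function $G^-$ is subharmonic and not harmonic, so $I=\frac1{2\pi}\int_\gamma\im\eta^-$ is nonzero. But the same integral over $H^k\gamma$ equals $I/d^k$, which is not an integer when $k$ is large. \BOX

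\section{The filled Julia set is cellular}

Theorem \ref{strict} is the implication $(1)\Rightarrow(3)$ of Theorem \ref{main}. In the other implications the Jacobian plays no role. Condition (3) lets us flow inward, keeping $\arg\varphi^+$ fixed, while $\Gamma$ decreases.

\begin{lemma}\label{flow}
Assume $|\rho|<1$ on $\cC$, and let $0<\delta<M$. There are $T>0$ and a smooth real vector field $Z$ on $U^+$, whose flow $\theta_s$ is defined for all $s\ge0$, such that:
\begin{enumerate}
\item[(i)] $\eta^+(Z)=-G^+$. Thus $G^+\circ\theta_s=e^{-s}G^+$, and the closed form $\im\eta^+$ is invariant under the flow and vanishes on $Z$.
\item[(ii)] $\Gamma\circ\theta_s\le\max(\Gamma,\delta)$.
\item[(iii)] $\Gamma\circ\theta_s\le\delta$ on $U^+\cap\{\Gamma\le M\}$, for all $s\ge T$.
\end{enumerate}
\end{lemma}

\pf{} At a point of $\Omega$, consider the tangent vectors $v$ with
\[\eta^+(v)=-G^+,\qquad v\cdot\log\Gamma<0.\]
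They form a convex set, and it is nonempty. Off $\cC$ we can also require $\eta^-(v)=0$, which gives $v\cdot\log\Gamma=-1$. On $\cC$, every solution of the first equation has $v\cdot\log\Gamma=-(1+\re\rho)<0$. The two conditions are invariant under $H$, and the second is open. A partition of unity on $\Omega/H$ therefore gives a smooth $H$-invariant field $Z_1$ on $\Omega$ that satisfies both.

Let $Z_0$ be any smooth field on $U^+$ with $\eta^+(Z_0)=-G^+$. Choose a smooth function $\chi$ that vanishes near $0$ and equals $1$ on $[\delta/2,\infty)$, and put
\[Z=\chi(\Gamma)Z_1+(1-\chi(\Gamma))Z_0.\]
Then (i) holds, and so does (ii), because $Z\cdot\Gamma<0$ where $\Gamma\ge\delta/2$. These two properties keep each forward trajectory in a compact subset of $U^+$ for any finite time, so $\theta_s$ is defined for all $s\ge0$. By \eqref{proper}, $Z\cdot\Gamma$ has a negative upper bound on $\{\delta\le\Gamma\le M\}$. This gives (iii). \BOX

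Under condition (2), choose a Riemannian metric on $\Omega/H$ and lift it to $\Omega$. By \eqref{proper}, the flow of $\nabla\Gamma/|\nabla\Gamma|^2$ gives, for any $M>0$, a diffeomorphism
\begin{equation}\label{product}
\Omega\cong\{\Gamma=M\}\times(0,\infty).
\end{equation}
Here $\Gamma$ is the second coordinate, and $H$ acts on the first factor only.

\medskip
\pf{ of Theorem \ref{main}} We have $(1)\Rightarrow(3)$, and $(3)\Rightarrow(2)$ is clear. It remains to prove $(2)\Rightarrow(1)$ and $(3)\Rightarrow(4)\Rightarrow(5)\Rightarrow(1)$. The sets
\[Q_\e=\{G^+<\e,\ G^-<\e\}\]
are bounded, and they form a basis of neighborhoods of $K$.

\smallskip
$(2)\Rightarrow(1)$. By \eqref{product}, $\C^2$ retracts onto $\{\Gamma\le\delta\}$ for each $\delta>0$. Let $N=\{\Gamma<\e^2\}$. A $1$-cycle in $N$ lies in $\{\Gamma\le\delta\}$ for some $\delta<\e^2$, so it bounds in $N$. Thus $H_1(N)=0$.

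The open sets $N^\pm=N\cap\{G^\pm<\e\}$ have union $N$ and intersection $Q_\e$. By the Mayer-Vietoris sequence, the map
\[H_0(Q_\e)\to H_0(N^+)\oplus H_0(N^-)\]
is injective. Since $K^\pm$ is a connected subset of $N^\pm$, any two points of $K$ have the same image under this map. So $K$ lies in one component of $Q_\e$ for every $\e$. Hence $K$ is connected, and so is $J$, by Theorem \ref{bs}(a).

\smallskip
$(3)\Rightarrow(4)$. Let $B$ be a closed round ball with $K$ in its interior, and let $C\ge1$ bound $G^+$ and $G^-$ on $B$. Fix $0<\e<1$. Apply Lemma \ref{flow} with $M=C^2$ and $\delta=\e^2/2$.

Choose an increasing diffeomorphism $\beta:(0,\infty)\to(0,\e)$ with $\beta(t)\le t$ for all $t$ and $\beta(t)=t$ for $t\le\e/2$. Define $h:\C^2\to\C^2$ to be the identity on $K^+$, and elsewhere put
\[h(p)=\theta_{s(p)}(p),\qquad s(p)=\log\frac{G^+(p)}{\beta(G^+(p))}.\]
The map $h$ is the identity on $\{G^+\le\e/2\}$. It embeds each level $\{G^+=t\}$ in the level $\{G^+=\beta(t)\}$, and $\beta'>0$. So $h$ is a smooth embedding of $\C^2$ into $\{G^+<\e\}$.

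Take $n$ so large that $Cd^{-n}\e e^T\le\delta$, and let $p\in H^n(B)$. Then $\Gamma(p)\le M$ and $G^-(p)\le Cd^{-n}\le\e/2$. We check that $G^-(h(p))\le\e$.
\begin{itemize}
\item If $G^+(p)\le\e/2$, then $h(p)=p$.
\item If $\e/2<G^+(p)\le\e e^T$, then $\Gamma(p)\le\delta$, so $\Gamma(h(p))\le\delta$ by (ii).
\item If $G^+(p)>\e e^T$, then $s(p)\ge T$, so $\Gamma(h(p))\le\delta$ by (iii).
\end{itemize}
In the last two cases $G^+(h(p))\ge\e/2$, and so $G^-(h(p))\le2\delta/\e=\e$.

Thus $h(H^n(B))$ is a smoothly embedded ball contained in $Q_{2\e}$. It has $K$ in its interior, since $H(K)=K$ and $h$ is the identity near $K$. As $\e$ is arbitrary, $K$ is cellular.

\smallskip
$(4)\Rightarrow(5)$. Let $B_1\supset B_2\supset\cdots$ be the balls. By the disk theorem of Palais \cite{P}, $\C^2\setminus{\rm int}\,B_1$ is diffeomorphic to $S^3\times[0,\infty)$, and each $B_n\setminus{\rm int}\,B_{n+1}$ is diffeomorphic to $S^3\times[0,1]$. Stacking these products gives $S^3\times\R$.

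\smallskip
$(5)\Rightarrow(1)$. Alexander duality gives $\check H^0(K)\cong H_3(\C^2\setminus K)\cong\mathbb Z$. So $K$ is connected, and so is $J$. \BOX

\pf{ of Corollary \ref{real}} By (4) and the continuity of \v Cech cohomology, $K$ is acyclic over $\mathbb Z/2$. Complex conjugation is an involution of $K$ with fixed set $K\cap\R^2$. By Smith's theorem \cite[III.7]{Br}, the fixed set of an involution of a compact $\mathbb Z/2$-acyclic space is $\mathbb Z/2$-acyclic. So $K\cap\R^2$ is nonempty and connected, and by Alexander duality it does not separate the plane. \BOX

\section{The doubly escaping set}

To compare two maps we join them by a path, which may leave the connectedness locus. So we need to know that high levels of $\Gamma$ are regular for every H\'enon map.

\begin{lemma}\label{high}
For any compact family of H\'enon maps with a given multidegree, there is $M$ such that $\Gamma$ has no critical point in $\{\Gamma\ge M\}$.
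\end{lemma}

\pf{} All the estimates below are uniform over the family. Encode the orbit of $p=(x_0,x_1)\in\Omega$ by the sequence
\[x_{j+1}=P_j(x_j)-b_jx_{j-1},\qquad j\in\mathbb Z,\]
where the indices of $P_j$ and $b_j$ are read modulo $m$. Choose $j$ so that $|x_j|$ is minimal. By invariance we may assume $1\le j\le m$. If one of $x_{j-1}$, $x_{j+1}$ is bounded, then $x_j$ is bounded, and hence so is $p$. So both $|x_{j-1}|$ and $|x_{j+1}|$ are large when $\Gamma(p)$ is large.

Use the B\"ottcher functions of the cyclic permutations of $F_1,\dots,F_m$. Where $x_{j\pm1}$ is large and $|x_j|<2|x_{j\pm1}|$, they give
\[G^\pm=c^\pm\log|x_{j\pm1}|+{\rm const}+O(1/|x_{j\pm1}|),\qquad c^\pm>0.\]
The error term is pluriharmonic in $(x_j,x_{j\pm1})$, so its gradient at our point is $O(1/|x_{j\pm1}|^2)$.

A tangent vector $v$ at $p$ is a triple with $\dot x_{j+1}+b_j\dot x_{j-1}=P_j'(x_j)\dot x_j$. Fix $r$ such that $|P_j(t)/P_j'(t)|\le|t|$ for $|t|\ge r$, and define
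\[
(\dot x_{j-1},\dot x_j,\dot x_{j+1})=
\begin{cases}
\big(x_{j-1},\ P_j(x_j)/P_j'(x_j),\ x_{j+1}\big)&\text{if }|x_j|\ge r,\\
\big(x_{j-1},\ 0,\ x_{j+1}-P_j(x_j)\big)&\text{if }|x_j|<r.
\end{cases}
\]
In both cases $\dot x_{j\pm1}=x_{j\pm1}+O(1)$ and $|\dot x_j|\le|x_{j\pm1}|$. Therefore
\[v\cdot G^\pm=c^\pm+O(1/|x_{j\pm1}|).\]
Both derivatives are positive when $\Gamma(p)$ is large, and then $v\cdot\Gamma>0$. \BOX

\pf{ of Corollary \ref{model}} The maps with a given multidegree form a connected parameter space. Join the two maps by a smooth path $H_\lambda$, $0\le\lambda\le1$, and take $M$ from Lemma \ref{high}. The functions $G^\pm_\lambda(p)$ are jointly continuous. Where they are positive they are jointly pluriharmonic in $p$ and the coefficients, and hence smooth.

The set $\{(\lambda,p):\Gamma_\lambda(p)=M\}$ is therefore a manifold which submerses onto $[0,1]$. Its quotient by $(\lambda,p)\mapsto(\lambda,H_\lambda p)$ is compact. Lift $\partial/\partial\lambda$ to an invariant vector field on this manifold and integrate it. We obtain a diffeomorphism from $\{\Gamma_0=M\}$ to $\{\Gamma_1=M\}$ that conjugates $H_0$ to $H_1$. Both maps satisfy condition (2) of Theorem \ref{main}, so \eqref{product} extends this diffeomorphism to the required conjugacy. \BOX

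\section{Fibers of the solenoid map}

Again let $H$ be dissipative with connected Julia set. Fix $r_0>R$ and put $t_0=\log r_0$. For $|\omega|=r_0$ let $\Delta_\omega\subset D_\omega$ be the closed disk $|x|\le r_0/3$. It contains the annulus
\[A_\omega=\{r_0/4<|x|<r_0/3\},\]
which surrounds $X_\omega$. Let $M$ bound $\Gamma$ on all the disks $\Delta_\omega$.

Since $\Phi$ is a semiconjugacy, it is enough to study the fibers over $\{z_0=\zeta\}$ when $t:=\log|\zeta|$ is at least $\max(t_0,M)$. By \eqref{trap} we then have
\begin{equation}\label{inV}
\{G^+\ge t,\ \Gamma\le M\}\subset\cV.
\end{equation}
These fibers partition $X_\zeta$. For each $n$, the function $\varphi^+\circ H^{-n}$ divides $X_\zeta$ into $d^n$ compact sets, which we call the $n$-pieces. A fiber is a nested intersection of pieces.

For large $n$ define $\zeta_n$ by $\arg\zeta_n=\arg\zeta$ and $\log|\zeta_n|=d^nt_0$. Following external rays carries the $n$-pieces of $X_\zeta$ to those of $X_{\zeta_n}$. The latter are the nonempty sets $H^n(X_\omega)$ with $\omega^{d^n}=\zeta_n$. They lie in the pairwise disjoint disks $H^n(\Delta_\omega)$, which are contained in $D_{\zeta_n}$ by \eqref{inV}.

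\begin{prop}\label{components}
The fibers of $\Phi$ in $X_\zeta$ are the connected components of $X_\zeta$.
\end{prop}

\pf{} A component lies in a single $n$-piece for every $n$, and hence in a fiber. Conversely, let $q_1$ and $q_2$ lie in one fiber. Given $0<\delta<M$, take $Z$ and $T$ from Lemma \ref{flow}, and choose $n$ with $\log(d^nt_0/t)\ge T$.

The external rays through $q_1$ and $q_2$ reach the level $G^+=d^nt_0$ in the same disk $H^n(\Delta_\omega)$. Let $\gamma$ be a path that goes out along the first ray, crosses this disk, and comes back along the second ray. The form $\im\eta^+$ vanishes along $\gamma$. Move each point $p$ of $\gamma$ to $\theta_s(p)$, where $s=\log(G^+(p)/t)$. This gives a path $\gamma'$ from $q_1$ to $q_2$ in the level $G^+=t$.

We have $\Gamma\le\delta$ on $\gamma'$. For points that come from the rays, where $\Gamma=0$, this follows from (ii). For points that come from the disk, where $\Gamma\le M$ and $s\ge T$, it follows from (iii). So $\gamma'\subset\cV$ by \eqref{inV}. By (i), $\im\eta^+$ vanishes along $\gamma'$, so $\varphi^+$ is constant on it.

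Thus $q_1$ and $q_2$ are joined in the compact set $D_\zeta\cap\{G^-\le\delta/t\}$. These sets decrease to $X_\zeta$ as $\delta\to0$, so $q_1$ and $q_2$ lie in one component of $X_\zeta$. \BOX

\begin{lemma}\label{thin}
The set $X_\zeta$ has zero area. For each $r>0$ and all large $n$, every point of $X_\zeta$ is at distance less than $r$ from an $n$-piece other than its own.
\end{lemma}

\pf{} Since $K^-$ has zero volume, almost every slice has zero area. The maps of Lemma \ref{motion} are quasiconformal, so they preserve null sets. Hence every slice has zero area.

Next, no nonempty open subset $O$ of $X_\zeta$ lies in a single fiber. Indeed, a leaf of $J^-_+$ is dense, so by Lemma \ref{motion} it meets $X_\zeta$ in a dense set. As $\Phi$ is injective on the leaf, $O$ would be a single point. The continuous function $G^-|_{D_\zeta}$ would then be harmonic in a punctured neighborhood of this point, hence harmonic across it, with a strict minimum there. This is impossible.

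So each disk of radius $r/2$ centered on $X_\zeta$ meets two different $n$-pieces once $n$ is large. Finitely many of these disks cover $X_\zeta$, and the second claim follows. \BOX

\pf{ of Theorem \ref{fibers}} By the maximum principle $X_\zeta$ does not separate $D_\zeta$, and so neither does any of its components. With Proposition \ref{components}, this proves the first assertion. The second is a length-area estimate.

Let $h_n:\C\to\C$ be the homeomorphism given by the motion of Lemma \ref{motion}, from time $d^nt_0+i\arg\zeta$ to time $t+i\arg\zeta$. It carries the $n$-pieces of $X_{\zeta_n}$ to those of $X_\zeta$. By Theorem \ref{slod} its dilatation is at most
\[\frac{d^nt_0-\log R}{t-\log R}=O(d^n).\]
So the $d^n$ annuli $A'_\omega=h_n(H^n(A_\omega))$ are pairwise disjoint and have modulus at least $cd^{-n}$, where $c>0$ is independent of $n$. Each of them separates one $n$-piece of $X_\zeta$ from all the others.

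Fix $a>0$ and $0<r<a/4$, and take $n$ as in Lemma \ref{thin}. Let $N_r$ be the $2r$-neighborhood of $X_\zeta$. Suppose the piece inside $A'_\omega$ contains a fiber $Y$ of diameter at least $a$. Since $Y$ is connected, it contains at least $\max(2,a/4r)$ points whose $2r$-neighborhoods are disjoint disks.

Let $\gamma$ be a closed curve in $A'_\omega$ that separates the two boundary components. It separates each point of $Y$ from the other pieces, so it passes within distance $r$ of each point of $Y$. Hence $\gamma$ has length at least $r$ in each of the disjoint disks, and length at least $a/4$ in $N_r$. Now use the metric which is Euclidean on $N_r$ and zero elsewhere in the definition of extremal length. We get
\[\area(A'_\omega\cap N_r)\ \ge\ (a/4)^2\,{\rm mod}(A'_\omega)\ \ge\ \frac{ca^2}{16}\,d^{-n}.\]
Summing over the disjoint annuli, the proportion of $n$-pieces that contain a fiber of diameter at least $a$ is at most
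\[\frac{16\,\area(N_r)}{ca^2}.\]
This bounds the measure of the set of points in $\{z_0=\zeta\}$ whose fiber has diameter at least $a$. The bound tends to $0$ with $r$, because $X_\zeta$ is compact with zero area. As $a$ is arbitrary, almost every fiber is a point. \BOX

Two questions are not settled here. By Proposition \ref{components}, $\Phi$ is a homeomorphism exactly when the slices $X_\zeta$ are totally disconnected, and we have not excluded a null set of nontrivial fibers for non-hyperbolic maps. Also, when $|b|=1$ each of the conditions (2)--(5) of Theorem \ref{main} still implies (1), but the proof of Theorem \ref{strict} does not apply. According to \cite{D2} no map with $|b|=1$ and connected Julia set is known, and there is no hyperbolic one \cite[Cor.~A.3]{BS7}.

\end{document}
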